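\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\uo}{{\underline\omega}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A universal limit on the decay of passive scalars]{A universal limit on the decay of passive scalars and the strange eigenmodes of Pierrehumbert}
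\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how fast an incompressible flow can dissipate a passive scalar. At a fixed diffusivity $\kappa$, the best general lower bound for bounded flows is doubly exponential in time, and it is attained. We show that this requires a finely tuned $\kappa$. For every flow of mean energy at most $U^2$, in every dimension, and for every initial datum, the decay rate is at most of order $U^2/\kappa$ for all but a small proportion of the small diffusivities of each size. This is the Batchelor scale law found numerically by Miles and Doering for energy-constrained stirring. The underlying estimate has a sharp form, and it confines superexponential decay to a set of diffusivities of zero capacity. For most quasi-periodic boundary conditions we obtain a rate independent of $\kappa$, for all bounded flows. As an application, we prove that Pierrehumbert's random shear flow has strange eigenmodes which govern the decay of every initial datum, for all $\kappa$ outside a set of zero capacity.
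\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Stirring sends a scalar to small scales, where diffusion removes it. The competition between the two effects is described by
\begin{equation}\label{eq:AD}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho,\qquad \rho(0)=\rho_0,
\end{equation}
on the torus $\T^d=\R^d/(2\pi\Z)^d$, $d\ge2$. Here $u=u(t,x)$ is a given divergence-free field, $\kappa>0$ is the diffusivity, and $\rho_0$ is mean-free. We write $\rho^\kappa$ for the solution and $\|\cdot\|$ for the $L^2$ norm with respect to normalized volume. The energy identity gives
\begin{equation}\label{eq:energy}
\log\frac{\|\rho_0\|}{\|\rho^\kappa(t)\|}=\kappa\int_0^t\frac{\|\nabla\rho^\kappa(s)\|^2}{\|\rho^\kappa(s)\|^2}\,\dd s .
\end{equation}
A bound on the decay rate is therefore a bound on the thinness of the filaments of $\rho^\kappa$.

Upper bounds on $\rho^\kappa$ are well understood for random flows. Blumenthal, Coti Zelati and Gvalani \cite{BCG} proved that Pierrehumbert's alternating shears mix exponentially fast when $\kappa=0$. Exponential decay at a rate independent of $\kappa$ was obtained for stochastic Navier--Stokes flows in \cite{BBPS}, and for flows of Pierrehumbert's type in \cite{CIS}.

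Lower bounds are much harder. Since Batchelor \cite{Bat}, one expects diffusion to arrest filamentation at a definite length, so that the decay is no faster than exponential. The computations of Miles and Doering \cite{MD} indicate a length $\kappa/U$ and a rate $U^2/\kappa$ for flows of energy $U^2$. Under an enstrophy constraint they indicate a length of order $\sqrt\kappa$ and a rate independent of $\kappa$. Yet the general lower bound on $\|\rho^\kappa(t)\|$ for bounded flows is of the form $\exp(-C\ee^{Ct})$ \cite{Poon,MD}, and Rowan \cite{Rowan} constructed a bounded flow on $\T^2$ for which such decay occurs. Exponential lower bounds are known for special classes of flows. These include shear flows \cite{HX}, flows that are white in time \cite{CC,Stacy}, and stochastic Navier--Stokes flows with nondegenerate forcing, where the rate is bounded by a negative power of $\kappa$ \cite{HPRY}.

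We show that an exponential lower bound holds for \emph{all} flows once a small set of diffusivities is excluded. By Rowan's example, some exclusion is necessary. The paper provides:
\begin{itemize}
\item[(a)] the rate $U^2/\kappa$ for arbitrary flows, data and times, and most $\kappa$, together with a sharp averaged form of this bound (Sections \ref{sec:det} and \ref{sec:long});
\item[(b)] a rate independent of $\kappa$ for arbitrary bounded flows and most quasi-periodic boundary conditions (Section \ref{sub:bloch});
\item[(c)] an application to the strange eigenmodes observed by Pierrehumbert \cite{Pie} (Section \ref{sec:pierre}).
\end{itemize}
Several of our exceptional sets are \emph{polar}, that is, of zero logarithmic capacity (Definition \ref{def:polar}). Such sets have Hausdorff dimension zero.

\subsection{The Pierrehumbert model}\label{sub:model}

Fix $\tau>0$. Let $\uo=(\omega_N)_{N\in\Z}$ be independent and uniformly distributed in $\T^2$, with $\omega_N=(\omega_N^1,\omega_N^2)$, and let $\theta$ be the left shift. On $\T^2$ set
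\begin{equation}\label{eq:pierre}
u(t,x)=\begin{cases}(\sin(x_2-\omega_N^1),\,0),& (2N-2)\tau\le t<(2N-1)\tau,\\
(0,\,\sin(x_1-\omega_N^2)),& (2N-1)\tau\le t<2N\tau .\end{cases}
\end{equation}
Pierrehumbert observed that, after a transient, the scalar settles into a statistically stationary pattern whose amplitude decays exponentially. He called this pattern a \emph{strange eigenmode}. Let $L_{\omega_1}$ be the solution operator of \eqref{eq:AD} over $[0,2\tau]$, acting on mean-free functions. Let $\lambda(\kappa)\in[-\infty,-\kappa]$ be the top Lyapunov exponent, per unit time, of the products $L_{\omega_N}\cdots L_{\omega_1}$.

\begin{thm}\label{thm:pierre}
For every $\eps>0$,
\begin{equation}\label{eq:quarter}
\frac1\eps\int_0^\eps\kappa\,\big(|\lambda(\kappa)|-\kappa\big)\,\dd\kappa\le\frac14 .
\end{equation}
Moreover, for all $\kappa$ outside a nonrandom polar set, $\lambda(\kappa)$ is finite and there is a random finite-dimensional space $E(\uo)\neq\{0\}$, with $L_{\omega_1}E(\uo)=E(\theta\uo)$, that has the following property. For every nonzero mean-free $\rho_0\in L^2(\T^2)$, almost surely,
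\[
\lim_{t\to\infty}\frac1t\log\|\rho^\kappa(t)\|=\lambda(\kappa),\qquad
\limsup_{N\to\infty}\frac1N\log\dist\Big(\frac{\rho^\kappa(2N\tau)}{\|\rho^\kappa(2N\tau)\|},\,E(\theta^N\uo)\Big)<0 .
\]
\end{thm}

\begin{rmk}\label{rmk:short}
One expects $\lambda(\kappa)$ to stay bounded as $\kappa\to0$. We do not prove this. We obtain a bound independent of $\kappa$ only for quasi-periodic boundary conditions (Theorem \ref{thm:bloch}). We also do not show that $\dim E=1$, and we do not settle the question, left open in \cite{BCG}, of a smooth time-periodic exponential mixer on $\T^2$.
\end{rmk}

\subsection{A general lower bound}\label{sub:general}

Randomness is not needed for the lower bound. From now on $u$ is any divergence-free field in $L^2_{\rm loc}([0,\infty);L^\infty(\T^d))$. This regularity only serves to make \eqref{eq:AD} well posed. For periodic boundary conditions our estimates depend on $u$ only through
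\[
\mathcal E(t):=\int_0^t\|u(s)\|_{H^{-1}}^2\,\dd s\le\int_0^t\|u(s)\|^2\,\dd s .
\]
Let $H$ be the space of real mean-free $L^2$ functions and $S_\kappa(t):H\to H$ the solution operator. Let $(\varphi_j)$ be an orthonormal basis of $H$ with $-\Delta\varphi_j=\mu_j\varphi_j$ and $1=\mu_1\le\mu_2\le\cdots$. Fix an eigenvalue $\mu$. Let $\Pi$ be the projection onto the modes with $\mu_j\le\mu$, let $n$ be its rank, and put $\Sigma=\mu_1+\dots+\mu_n$.

\begin{thm}\label{thm:main}
Let $\rho_0\in H$ satisfy $\delta:=\|\Pi\rho_0\|/\|\rho_0\|>0$. There is $C=C(d,\mu,\delta)$ such that for all $u$ and all $t,\eps,A>0$,
\begin{equation}\label{eq:main}
\|\Pi\rho^\kappa(t)\|\ge\exp\Big(-\kappa\mu t-A\Big(1+\frac{\mathcal E(t)}{\eps}\Big)\Big)\|\rho_0\|
\end{equation}
for all $\kappa\in[\eps,2\eps]$ outside a set of measure at most $C\eps\,\ee^{-A/C}$.
\end{thm}

Every nonzero datum is covered by some $\mu$. Since \eqref{eq:main} concerns finitely many modes, it also bounds all negative Sobolev norms from below. If $\mathcal E(t)\le U^2t$, then \eqref{eq:energy} and \eqref{eq:main} give
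\[
\frac1t\int_0^t\frac{\|\nabla\rho^\kappa\|^2}{\|\rho^\kappa\|^2}\,\dd s\le\mu+\frac A{\kappa t}+2A\,\frac{U^2}{\kappa^2},
\]
which is the limiting length $\kappa/U$ of \cite{MD}. The exceptional set depends on $t$, but the following statements hold in the long-time limit.

\begin{cor}\label{cor:long}
Suppose $U^2:=\limsup_{t\to\infty}\mathcal E(t)/t<\infty$, and let $\rho_0\in H\setminus\{0\}$.
\begin{itemize}
\item[(a)] The set of $\kappa>0$ for which $t^{-1}\log\|\rho^\kappa(t)\|\to-\infty$ is polar.
\item[(b)] There is $C=C(d,\rho_0)$ such that, for almost every $\kappa>0$,
\[
\liminf_{t\to\infty}\frac{\log\|\rho^\kappa(t)\|}{t\log\log t}\ge-\frac{CU^2}{\kappa}.
\]
\end{itemize}
\end{cor}

For data in $\ran\Pi$ the estimate has a sharp form. For a divergence-free field $v$ define
\begin{equation}\label{eq:q}
q(v):=\sum_{j\le n<l}\frac{\langle v\cdot\nabla\varphi_j,\varphi_l\rangle^2}{\mu_l-\mu_j}.
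\end{equation}
The eigenvalues are integers, so $\mu_l-\mu_j\ge\mu_l/(\mu+1)$ in this sum. Multiplication by $\nabla\varphi_j$ is bounded on $H^{-1}$, and hence $q(v)\le c_{d,\mu}\|v\|^2_{H^{-1}}$. Determinants below are taken on $\ran\Pi$.

\begin{thm}\label{thm:sharp}
For all $u$ and all $t,\eps>0$,
\begin{equation}\label{eq:sharp}
\frac1\eps\int_0^\eps\kappa\,\log\frac{\ee^{-\kappa\Sigma t}}{|\det\Pi S_\kappa(t)\Pi|}\,\dd\kappa\le\int_0^tq(u(s))\,\dd s .
\end{equation}
The logarithm is nonnegative, and it is at least $\log\big(\ee^{-\kappa\mu t}\|\rho_0\|/\|\Pi\rho^\kappa(t)\|\big)$ for every nonzero $\rho_0\in\ran\Pi$. For $\mu=1$ and any $t,\eps$, the constant $1$ on the right of \eqref{eq:sharp} cannot be lowered.
\end{thm}

The factor $\log\log t$ disappears for stationary flows. We call a measurable family $(u_\omega)_{\omega\in\Omega}$ of fields as above \emph{stationary} if there are $T>0$ and an invertible ergodic transformation $\theta$ of the Lebesgue probability space $(\Omega,\P)$ such that $u_\omega(t+T)=u_{\theta\omega}(t)$ and $\E\,\mathcal E(T)<\infty$. This covers \eqref{eq:pierre} and all time-periodic flows, and it involves no nondegeneracy condition. Let $\lambda_1(\kappa)\ge\lambda_2(\kappa)\ge\cdots$ be the Lyapunov exponents of \eqref{eq:AD} on $H$, per unit time and with multiplicity.

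\begin{thm}\label{thm:stat}
For a stationary flow and every $\eps>0$,
\[
\frac1\eps\int_0^\eps\kappa\sum_{j=1}^n\big(|\lambda_j(\kappa)|-\kappa\mu_j\big)\,\dd\kappa\le\frac1T\,\E\int_0^Tq(u(s))\,\dd s .
\]
For $\kappa$ outside a polar set, all the $\lambda_j(\kappa)$ are finite. In particular, a time-periodic flow has infinitely many nonzero Floquet multipliers for all $\kappa$ outside a polar set.
\end{thm}

Finally, we fix $\kappa$ and vary the boundary condition. For $\xi\in\R^d$, let $\ee^{i\xi\cdot x}\rho_\xi(t,x)$ be the solution of \eqref{eq:AD} on $\R^d$ with $\rho_\xi$ periodic and $\rho_\xi(0)=\rho_0$. Put $W(t)=\int_0^t\|u(s)\|_{L^\infty}\dd s$.

\begin{thm}\label{thm:bloch}
Let $\rho_0\in L^2(\T^d;\C)$ be nonzero. There is $C=C(d,\rho_0)$ such that for all $u$ and all $\kappa,t,A>0$,
\[
\|\rho_\xi(t)\|\ge\exp\big(-A(1+W(t)+\kappa t)\big)\|\rho_0\|
\]
for all $\xi\in[0,1]^d$ outside a set of measure at most $C\ee^{-A/C}$.
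\end{thm}

For bounded flows and $\kappa\le1$ this rate does not depend on $\kappa$, and it corresponds to Batchelor's length $\sqrt\kappa$. The exceptional set may depend on $\kappa$ and $t$, and it may contain $\xi=0$.

\subsection{Discussion}\label{sub:discussion}

The obstacle to lower bounds is cancellation. The flow can return mass from high frequencies with just the right phase to erase the low modes. The results for random flows cited above use the noise to make this unlikely. We show instead that it cannot happen for many values of $\kappa$ at once.

Two facts are responsible. First, advection is skew-adjoint, so \eqref{eq:AD} remains contractive for \emph{complex} $\kappa$ with $\Re\kappa>0$. The normalized determinant $a(\kappa)=\ee^{\kappa\Sigma t}\det\Pi S_\kappa(t)\Pi$ is therefore holomorphic and bounded by $1$ in a half-plane. Second, no cancellation is possible once $\kappa$ is large compared with $\mathcal E(t)$. Potential theory carries this information down to small $\kappa$. The loss in Harnack's inequality on a half-plane is exactly the factor $1/\kappa$ of the conjectured law.

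The tools have a long history. Subharmonicity was introduced into the study of Lyapunov exponents by Herman \cite{Herman}. Inequality \eqref{eq:sharp} is analogous to the sum rules used by Deift and Killip \cite{DK} for Schr\"odinger operators. The closest method that we know is that of Denisov \cite{Den}, who used analyticity in a parameter multiplying the generator to study Schr\"odinger evolutions for typical values of that parameter. In homogenization, analyticity in $\kappa$ underlies the bounds of Avellaneda and Majda \cite{AM}, in which stirring adds at most $\|u\|_{H^{-1}}^2/\kappa$, up to a constant, to the effective diffusivity. Theorem \ref{thm:sharp} says that a bound of this form survives, on average in $\kappa$, with no separation of scales and arbitrary time dependence. Its extremizing sequence is Taylor dispersion \cite{Taylor}.

For time-periodic flows, Liu and Haller \cite{LH} obtained strange eigenmodes from an inertial manifold, under a spectral gap condition. Theorem \ref{thm:stat} gives their existence without such a condition, but it does not give their completeness. For recent work on the power spectrum of scalars advected by \eqref{eq:pierre}, see \cite{BC}.

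\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains two lemmas on bounded holomorphic functions and recalls the multiplicative ergodic theorem. Section \ref{sec:det} studies the low-mode determinant and proves Theorem \ref{thm:main} and inequality \eqref{eq:sharp}. Section \ref{sec:long} treats long times, stationary flows and quasi-periodic boundary conditions. Section \ref{sec:pierre} proves Theorem \ref{thm:pierre}. Appendix \ref{app:shear} contains a perturbation lemma for the sine shear and the sharpness of \eqref{eq:sharp}.

\section{Holomorphic functions and linear cocycles}\label{sec:prelim}

\subsection{Bounded holomorphic functions on a half-plane}

Let $\C_+=\{\Re z>0\}$, and let $a\not\equiv0$ be holomorphic on $\C_+$ with $|a|\le1$. Factoring out the Blaschke product of its zeros $w_j$ (see \cite[Chapter II]{Garnett}) gives, for real $\kappa>0$,
\begin{equation}\label{eq:factor}
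-\log|a(\kappa)|=h(\kappa)+\sum_jG(\kappa,w_j),\qquad
G(\kappa,w)=\log\frac{|\kappa+w|}{|\kappa-w|}=\frac12\log\Big(1+\frac{4\kappa\Re w}{|\kappa-w|^2}\Big).
\end{equation}
Here $h\ge0$ is harmonic on $\C_+$. By Harnack's inequality,
\begin{equation}\label{eq:harnack}
\kappa\mapsto\kappa h(\kappa)\quad\text{is nondecreasing on }(0,\infty).
\end{equation}

\begin{lem}\label{lem:sumrule}
Suppose that $|a(\kappa)|\ge1-m/\kappa$ for all $\kappa>0$. Then for every $\eps>0$,
\[
\frac1\eps\int_0^\eps\kappa\log\frac1{|a(\kappa)|}\,\dd\kappa\le m .
\]
\end{lem}

\begin{proof}
Multiply \eqref{eq:factor} by $\kappa$ and let $\kappa\to\infty$. The left side has upper limit at most $m$, and $\kappa G(\kappa,w)\to2\Re w$. By \eqref{eq:harnack} and Fatou's lemma,
\[
\sup_{\kappa>0}\kappa h(\kappa)+\sum_j2\Re w_j\le m .
\]
It remains to show that $\eps^{-1}\int_0^\eps\kappa G(\kappa,w)\,\dd\kappa\le2\Re w$. Since $G(\kappa,w)\le G(\kappa,\Re w)$, we may take $w$ real. By scaling we may take $\eps=1$. Then
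\[
\int_0^1\kappa\log\Big|\frac{\kappa+w}{\kappa-w}\Big|\,\dd\kappa=w+\frac{1-w^2}2\log\Big|\frac{1+w}{1-w}\Big| .
\]
The last term is at most $0$ if $w\ge1$. If $w<1$ it equals $(1-w^2)\operatorname{artanh}w\le w$.
\end{proof}

\begin{defn}\label{def:polar}
A compactly supported probability measure $\nu$ on $(0,\infty)$ is \emph{admissible} if
\[
\sup_{w\in\C}\int\log^+\frac1{|\kappa-w|}\,\dd\nu(\kappa)<\infty .
\]
A Borel subset of $(0,\infty)$ is \emph{polar} if it is null for every admissible measure.
\end{defn}

This is the usual notion of zero logarithmic capacity \cite{Ransford}. Countable sets and countable unions of polar sets are polar. By Frostman's lemma, polar sets have Hausdorff dimension zero. To check that a set is polar, it is enough to consider measures supported in an interval $[\eps,2\eps]$.

The next lemma is a version of Cartan's estimate which keeps track of the distance to the boundary.

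\begin{lem}\label{lem:cartan}
Suppose that $|a(\kappa_0)|\ge\ee^{-M}$ for some $\kappa_0,M>0$. Let $0<\eps\le\kappa_0/2$ and $Q=M\kappa_0/\eps$.
\begin{itemize}
\item[(i)] For every $A>0$, $\Leb\{\kappa\in[\eps,2\eps]:-\log|a(\kappa)|>AQ\}\le48\,\eps\,\ee^{-A/14}$.
\item[(ii)] If $\nu$ is admissible and supported in $[\eps,2\eps]$, then $\int-\log|a|\,\dd\nu\le C_{\nu,\eps}\,Q$.
\end{itemize}
\end{lem}

\begin{proof}
We have $|\kappa_0+w|^2=|\kappa_0-w|^2+4\kappa_0\Re w$. The inequality $\log(1+x)\ge x/(1+x)$ therefore gives
\begin{equation}\label{eq:Glow}
G(\kappa_0,w)\ge\frac{2\kappa_0\Re w}{|\kappa_0+w|^2}.
\end{equation}
Let $\kappa\in[\eps,2\eps]$ and $w\in\C_+$.

Suppose first that $|\kappa-w|\ge\kappa/2$. Then $|\kappa+w|\le5|\kappa-w|$. Also $|\kappa_0+w|\le(\kappa_0/\kappa)|\kappa+w|$. Hence
\[
G(\kappa,w)\le\frac{2\kappa\Re w}{|\kappa-w|^2}\le\frac{50\kappa\Re w}{|\kappa+w|^2}\le25\,\frac{\kappa_0}\kappa\,G(\kappa_0,w).
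\]
Suppose next that $|\kappa-w|<\kappa/2$. Then $G(\kappa,w)\le\log(5\eps/|\kappa-w|)$. Moreover $\Re w\ge\eps/2$ and $|\kappa_0+w|\le5\kappa_0/2$, so \eqref{eq:Glow} gives $G(\kappa_0,w)\ge\eps/(7\kappa_0)$.

By \eqref{eq:factor} at $\kappa_0$, at most $7Q$ zeros fall in the second case for some $\kappa\in[\eps,2\eps]$. Call them $w_1,\dots,w_J$, with multiplicity. Using \eqref{eq:harnack} for $h$, we obtain
\[
-\log|a(\kappa)|\le25Q+\sum_{j=1}^J\ell_j(\kappa),\qquad \ell_j(\kappa)=\log^+\frac{5\eps}{|\kappa-w_j|},\qquad\kappa\in[\eps,2\eps].
\]
This proves (ii). The average of $\ee^{\ell_j/2}$ over $[\eps,2\eps]$ is at most $8$. Since $J\le7Q$, convexity gives the same bound for the average of $\exp(\sum_j\ell_j/(14Q))$. The average of $|a|^{-1/(14Q)}$ is thus at most $8\ee^{25/14}\le48$, and (i) follows from Chebyshev's inequality.
\end{proof}

\subsection{Linear cocycles}

We use the following form of the subadditive and multiplicative ergodic theorems \cite{Ruelle,GTQ}.

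\begin{thm}\label{thm:MET}
Let $\theta$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\omega\mapsto\mathcal L_\omega$ be a strongly measurable family of compact contractions of a separable Hilbert space $H$, and set $\mathcal L^N_\omega=\mathcal L_{\theta^{N-1}\omega}\cdots\mathcal L_\omega$. There are constants $0\ge\chi_1\ge\chi_2\ge\dots\ge-\infty$ such that, almost surely,
\[
\lim_{N\to\infty}\frac1N\log\|{\wedge^j}\mathcal L_\omega^N\|=\chi_1+\dots+\chi_j\qquad\text{for all }j .
\]
If $\chi_1>-\infty$, there is a measurable splitting $H=E(\omega)\oplus F(\omega)$ into closed subspaces, with $0<\dim E(\omega)<\infty$ and $\mathcal L_\omega E(\omega)=E(\theta\omega)$, such that almost surely
\[
\lim_{N\to\infty}\frac1N\log\|\mathcal L^N_\omega w\|=\chi_1\ \ \text{for }w\in E(\omega)\setminus\{0\},\qquad
F(\omega)=\Big\{w:\limsup_{N\to\infty}\frac1N\log\|\mathcal L^N_\omega w\|<\chi_1\Big\}.
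\]
\end{thm}

\section{The low-mode determinant}\label{sec:det}

\subsection{Complex diffusivity}

We recall some standard facts. For $\kappa>0$, equation \eqref{eq:AD} has a unique solution in $C([0,t];H)\cap L^2(0,t;H^1)$. The operator $S_\kappa(t)$ is a contraction, and it is compact for $t>0$ by the Aubin--Lions lemma. Let $P_K$ be the projection onto $H_K=\operatorname{span}_\C(\varphi_1,\dots,\varphi_K)$. Let $S^K_\kappa(t)$ be the solution matrix of the Galerkin system
\[
\dot\rho=-\kappa A\rho-B(t)\rho,\qquad A=-\Delta|_{H_K},\qquad B(t)=P_K(u(t)\cdot\nabla)P_K .
\]
For $\kappa>0$ and each $t$, $S_\kappa^K(t)P_K\rho_0$ converges weakly to $S_\kappa(t)\rho_0$. The matrix $S^K_\kappa(t)$ is an entire function of $\kappa$. The matrix $B(t)$ is real and antisymmetric in the basis $(\varphi_j)$.

\begin{prop}\label{prop:det}
Let $t>0$ and $m=\int_0^tq(u(s))\,\dd s$. Let $\rho_0\in H$ satisfy $\|\rho_0\|=1$ and $\delta=\|\Pi\rho_0\|>0$. There is a holomorphic function $a$ on $\C_+$ with $|a|\le1$ such that, for all real $\kappa>0$,
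\begin{align}
\|\Pi\rho^\kappa(t)\|&\ge\ee^{-\kappa\mu t}|a(\kappa)|,\label{eq:lower}\\
\delta-|a(\kappa)|&\le\Big(\frac{m\,(1-|a(\kappa)|^2)}{2\kappa}\Big)^{1/2}.\label{eq:anchor}
\end{align}
If $\delta=1$, then $|a(\kappa)|=\ee^{\kappa\Sigma t}|\det\Pi S_\kappa(t)\Pi|$ for $\kappa>0$.
\end{prop}

\begin{proof}
Let $w_1,\dots,w_{n-1}$ be an orthonormal basis of the orthogonal complement of $\Pi\rho_0$ in $\ran\Pi$. Fix $K>n$ and put $w_n=P_K\rho_0$. In the Hilbert space $\wedge^nH_K$ define
\[
\Psi(s)=\ee^{\kappa\Sigma s}\,S^K_\kappa(s)w_1\wedge\dots\wedge S^K_\kappa(s)w_n,\qquad
\Phi=\varphi_1\wedge\dots\wedge\varphi_n,\qquad a_K(\kappa)=\langle\Psi(t),\Phi\rangle .
\]
The function $a_K$ is entire. We have $\|\Psi(0)\|\le1$ and $|\langle\Psi(0),\Phi\rangle|=\delta$.

\smallskip
\noindent\textbf{Step (1): contraction.}
For a matrix $X$ on $H_K$, let $X^{(n)}$ act on $\wedge^nH_K$ by the Leibniz rule. Then
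\[
\dot\Psi=-\kappa\mathcal A\Psi-\mathcal B\Psi,\qquad \mathcal A=A^{(n)}-\Sigma,\qquad\mathcal B=B^{(n)} .
\]
The eigenvalues of $A^{(n)}$ are the sums $\mu_{j_1}+\dots+\mu_{j_n}$ with $j_1<\dots<j_n$. Hence $\mathcal A\ge0$ and $\mathcal A\Phi=0$. The operator $\mathcal B$ is skew-adjoint, so
\begin{equation}\label{eq:Psienergy}
\|\Psi(t)\|^2+2\Re\kappa\int_0^t\|\mathcal A^{1/2}\Psi\|^2\,\dd s=\|\Psi(0)\|^2\le1 .
\end{equation}
In particular $|a_K|\le1$ on $\C_+$.

\smallskip
\noindent\textbf{Step (2): comparison with the solution.}
Let $\kappa>0$. The same computation in $\wedge^{n-1}H_K$ gives $\|{\wedge^{n-1}}S^K_\kappa(t)\|\le\ee^{-\kappa(\Sigma-\mu)t}$, because $\mu_n=\mu$. Therefore
\[
|a_K(\kappa)|=\ee^{\kappa\Sigma t}\,\|\Pi S_\kappa^K(t)w_1\wedge\dots\wedge\Pi S_\kappa^K(t)w_n\|\le\ee^{\kappa\mu t}\,\|\Pi S^K_\kappa(t)P_K\rho_0\| .
\]

\smallskip
\noindent\textbf{Step (3): the loss from the low modes.}
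For $j\le n<l\le K$, let $\Phi_{jl}$ be $\Phi$ with the factor $\varphi_j$ replaced by $\varphi_l$. These vectors are orthonormal and satisfy $\mathcal A\Phi_{jl}=(\mu_l-\mu_j)\Phi_{jl}$. The diagonal entries of $B$ vanish, so
\[
\mathcal B\Phi=\sum_{j\le n<l\le K}\langle u\cdot\nabla\varphi_j,\varphi_l\rangle\,\Phi_{jl}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:q},
\[
\Big|\frac{\dd}{\dd s}\langle\Psi,\Phi\rangle\Big|=|\langle\Psi,\mathcal B\Phi\rangle|\le q(u(s))^{1/2}\,\|\mathcal A^{1/2}\Psi\| .
\]
Since $\|\Psi(t)\|\ge|a_K(\kappa)|$, identity \eqref{eq:Psienergy} gives $2\kappa\int_0^t\|\mathcal A^{1/2}\Psi\|^2\dd s\le1-|a_K(\kappa)|^2$. Integrating in time proves \eqref{eq:anchor} for $a_K$.

\smallskip
\noindent\textbf{Step (4): the limit.}
Up to the factor $\ee^{\kappa\Sigma t}$, $a_K(\kappa)$ is the determinant of the $n\times n$ matrix $\langle S_\kappa^K(t)w_j,\varphi_i\rangle$. It therefore converges for each real $\kappa>0$. By Step (1) and Vitali's theorem, $a_K$ converges on $\C_+$ to a holomorphic function $a$ with $|a|\le1$. Steps (2) and (3) pass to the limit. If $\delta=1$, then $w_1,\dots,w_n$ is an orthonormal basis of $\ran\Pi$, which gives the last assertion.
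\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Apply Proposition \ref{prop:det} with $\delta=1$. Squaring \eqref{eq:anchor} and using $1-|a|^2\le2(1-|a|)$ gives $|a(\kappa)|\ge1-m/\kappa$. Lemma \ref{lem:sumrule} now yields \eqref{eq:sharp}. The two statements about the logarithm follow from $|a|\le1$ and \eqref{eq:lower}. Sharpness is proved in Proposition \ref{prop:taylor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Normalize $\|\rho_0\|=1$, and let $a=a_t$ be given by Proposition \ref{prop:det}. Take $\kappa_0=\max\{2m/\delta^2,2\eps\}$. By \eqref{eq:anchor}, $|a(\kappa_0)|\ge\delta/2$. So Lemma \ref{lem:cartan} applies with $M=\log(2/\delta)$. Since $m\le c_{d,\mu}\mathcal E(t)$,
\[
Q=\frac{M\kappa_0}\eps\le C_1\Big(1+\frac{\mathcal E(t)}\eps\Big),\qquad C_1=C_1(d,\mu,\delta).
\]
If \eqref{eq:main} fails at $\kappa$, then \eqref{eq:lower} gives $-\log|a(\kappa)|>(A/C_1)Q$. By Lemma \ref{lem:cartan}(i), such $\kappa$ form a subset of $[\eps,2\eps]$ of measure at most $48\eps\,\ee^{-A/(14C_1)}$.
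\end{proof}

With the same choices, Lemma \ref{lem:cartan}(ii) shows that for every admissible $\nu$ on $[\eps,2\eps]$,
\begin{equation}\label{eq:nu}
\int-\log|a_t(\kappa)|\,\dd\nu(\kappa)\le C\,(1+\mathcal E(t)),
\end{equation}
where $C$ does not depend on $u$ or $t$.

\section{Long times, stationary flows and boundary conditions}\label{sec:long}

\subsection{Long-time bounds}

\begin{proof}[Proof of Corollary \ref{cor:long}]
Choose $\mu$ with $\Pi\rho_0\ne0$.

(a) Let $\nu$ be admissible on $[\eps,2\eps]$. Divide \eqref{eq:nu} by $t$ and apply Fatou's lemma along integer times. We find that $\liminf_t(-t^{-1}\log|a_t(\kappa)|)<\infty$ for $\nu$-almost every $\kappa$. By \eqref{eq:lower}, the set in (a) is $\nu$-null. It is Borel, since $\|\rho^\kappa(t)\|$ is continuous in $\kappa$ and monotone in $t$.

(b) Fix $\eps$. Apply Theorem \ref{thm:main} with $t=2^k$ and $A=2C\log k$. The exceptional sets have measure at most $C\eps k^{-2}$. By the Borel--Cantelli lemma, almost every $\kappa\in[\eps,2\eps]$ lies in only finitely many of them. The norm is nonincreasing in time. So for such $\kappa$, large $k$ and $2^{k-1}\le t\le2^k$,
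\[
\log\frac{\|\rho_0\|}{\|\rho^\kappa(t)\|}\le2\kappa\mu t+2C\log k\,\Big(1+\frac{\mathcal E(2^k)}\eps\Big)\le\Big(\frac{8CU^2}\kappa+o(1)\Big)\,t\log\log t .
\]
Now let $\eps$ range over the integer powers of $2$.
\end{proof}

\subsection{Stationary flows}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
The exponents are $\lambda_j=\chi_j/T$, where the $\chi_j$ are given by Theorem \ref{thm:MET} for the cocycle $S_\kappa(T)$. Let $a_t$ be the function of Proposition \ref{prop:det} with $\delta=1$. It now depends on $\omega$. Since $\|{\wedge^n}S_\kappa(t)\|\ge|\det\Pi S_\kappa(t)\Pi|$, for each $\kappa$ we have almost surely
\begin{equation}\label{eq:liminf}
\sum_{j\le n}\big(|\lambda_j(\kappa)|-\kappa\mu_j\big)\le\liminf_{N\to\infty}\frac{-\log|a_{NT}(\kappa)|}{NT}.
\end{equation}
The left side is deterministic, and the terms on the right are nonnegative. Take expectations, integrate against $\eps^{-1}\kappa\,\dd\kappa$ on $(0,\eps)$, and apply Fatou's lemma. The first assertion then follows from \eqref{eq:sharp} and stationarity.

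Integrating \eqref{eq:liminf} against an admissible $\nu$ instead, and using \eqref{eq:nu}, shows that $\lambda_n(\kappa)>-\infty$ for $\nu$-almost every $\kappa$. Thus $\{\lambda_n=-\infty\}$ is polar. Taking the union over all $\mu$ proves the second assertion.

For a time-periodic flow, take $\Omega$ to be a point. Then $\exp(T(\lambda_1+\dots+\lambda_j))$ is the spectral radius of $\wedge^jS_\kappa(T)$. This radius is the product of the $j$ largest moduli of eigenvalues of the compact operator $S_\kappa(T)$, counted with multiplicity. If it is positive for every $j$, there are infinitely many nonzero eigenvalues.
\end{proof}

\subsection{Quasi-periodic boundary conditions}\label{sub:bloch}

Here the complex parameter is $\xi$. Conservation of mass plays the role that large $\kappa$ played above.

\begin{proof}[Proof of Theorem \ref{thm:bloch}]
Normalize $\|\rho_0\|=1$. Choose $k\in\Z^d$ with $\delta:=|\widehat\rho_0(k)|>0$, and let $R=|k|+\sqrt d$. The periodic function $\rho_\xi$ solves
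\begin{equation}\label{eq:twist}
\partial_t\rho_\xi+u\cdot(\nabla+i\xi)\rho_\xi=\kappa(\nabla+i\xi)^2\rho_\xi .
\end{equation}
Consider a Fourier--Galerkin truncation of \eqref{eq:twist} that contains the mode $k$. Its solution is entire in $\xi=\alpha+i\eta\in\C^d$. Write $\nabla+i\xi=D-\eta$ with $D=\nabla+i\alpha$. Both $u\cdot D$ and $\eta\cdot D$ are skew-adjoint, so
\[
\frac12\frac{\dd}{\dd t}\|\rho_\xi\|^2\le\big(|\eta|\,\|u\|_{L^\infty}+\kappa|\eta|^2\big)\|\rho_\xi\|^2 .
\]
The $k$-th Fourier coefficient of $\rho_\xi(t)$ is thus at most $\exp(|\eta|W(t)+\kappa|\eta|^2t)$ in modulus. At $\xi=-k$ this coefficient is constant in time, because $(\nabla-ik)\ee^{ik\cdot x}=0$ and $u$ is divergence-free.

Fix a unit vector $\vartheta\in\R^d$, and put $M_0=2RW(t)+4R^2\kappa t$. Remove the truncation by Vitali's theorem, along the complex line $\xi=-k+z\vartheta$. We obtain a holomorphic function $f$ on $\{|z|<2R\}$ with
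\[
|f|\le1,\qquad|f(0)|=\delta\ee^{-M_0},\qquad|f(r)|\le\|\rho_{-k+r\vartheta}(t)\|\quad\text{for }0\le r\le R .
\]
The map $\zeta\mapsto2R(1-\zeta)/(1+\zeta)$ sends $\C_+$ onto this disc, $1$ to $0$, and $[1/3,1]$ onto $[0,R]$. Apply Lemma \ref{lem:cartan}(i) to the composition, with $\kappa_0=1$, $M=M_0+\log(2/\delta)$ and $\eps\in\{1/3,1/2\}$. This gives
\[
\Leb\{r\in[0,R]:-\log|f(r)|>3AM\}\le CR\,\ee^{-A/14}
\]
with an absolute constant $C$. Now integrate in polar coordinates over the ball of radius $R$ about $-k$, which contains $[0,1]^d$. Since $M\le C(d,\rho_0)(1+W(t)+\kappa t)$, the theorem follows.
\end{proof}

\section{Application to Pierrehumbert}\label{sec:pierre}

Theorem \ref{thm:stat} already gives a finite exponent. It remains to show that every initial datum decays at that rate. Section \ref{sub:irred} proves that the solution operators have no common invariant subspace, and Section \ref{sub:wrap} concludes with a zero--one law.

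\subsubsection*{Notation}
For $\omega\in\T^2$ write $L_\omega=\mathsf V_{\omega^2}\mathsf H_{\omega^1}$, where
\[
\mathsf H_\beta=\exp\big(\tau(\kappa\Delta-\sin(x_2-\beta)\partial_1)\big),\qquad
\mathsf V_\beta=\exp\big(\tau(\kappa\Delta-\sin(x_1-\beta)\partial_2)\big).
\]
For complex $\beta$, the drift is $\Delta$-bounded with relative bound zero. Hence $\omega\mapsto L_\omega$ is real-analytic in operator norm \cite[Chapter IX, \S2]{Kato}. Let $e_k=\ee^{ik\cdot x}$. For $p,j,j'\in\Z$ set
\begin{equation}\label{eq:entries}
b_\kappa(p;j',j)=\ee^{-\kappa\tau p^2}\big\langle\exp\big(\tau(\kappa\partial_y^2-ip\sin y)\big)\ee^{ijy},\ee^{ij'y}\big\rangle_{L^2(\T)} .
\end{equation}
Changing $\beta$ conjugates $\mathsf H_\beta$ and $\mathsf V_\beta$ by a translation. Their Fourier series in $\beta$ are therefore $\sum_r\ee^{-ir\beta}\mathsf H^{(r)}$ and $\sum_s\ee^{-is\beta}\mathsf V^{(s)}$, where
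\[
\mathsf H^{(r)}e_k=b_\kappa(k_1;k_2+r,k_2)\,e_{k+(0,r)},\qquad
\mathsf V^{(s)}e_k=b_\kappa(k_2;k_1+s,k_1)\,e_{k+(s,0)} .
\]
Note that $b_\kappa(0;j',j)\ne0$ exactly when $j'=j$.

\subsection{Irreducibility}\label{sub:irred}

\begin{lem}\label{lem:entries}
There is a countable set $\mathcal Z\subset(0,\infty)$ such that $b_\kappa(p;j',j)\neq0$ whenever $\kappa\notin\mathcal Z$ and $p\ne0$.
\end{lem}

\begin{proof}
Each entry is real-analytic in $\kappa>0$, so it suffices to show that it is nonzero for large $\kappa$. Apply Lemma \ref{lem:shear} with $\zeta=p/\kappa$. Since $\kappa\tau\gamma(\zeta)\to0$,
\[
\ee^{\kappa\tau p^2}b_\kappa(p;j',j)=\big(c_{j'}c_{-j}+o(1)\big)(p/\kappa)^{|j|+|j'|}+O(\ee^{-\kappa\tau/2})\qquad\text{as }\kappa\to\infty,
\]
and $c_{j'}c_{-j}\ne0$.
\end{proof}

\begin{prop}\label{prop:irred}
Let $\kappa\notin\mathcal Z$. If a closed subspace $Y\subset H$ satisfies $L_\omega Y\subset Y$ for all $\omega\in\T^2$, then $Y=\{0\}$ or $Y=H$.
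\end{prop}

\begin{proof}
Assume $Y\ne\{0\}$. Taking Fourier coefficients in $\omega$ shows that the complexification $Y_\C$ is invariant under every $\mathsf V^{(s)}\mathsf H^{(r)}$.

The operator $\mathsf V^{(0)}\mathsf H^{(0)}$ is diagonal. Its entries are nonzero by Lemma \ref{lem:entries}, and at most $\ee^{-\kappa\tau|k|^2}$ in modulus by \eqref{eq:entries}. Its eigenspaces are thus finite-dimensional. By Runge's theorem, the projections onto them are norm limits of polynomials in the operator, so they preserve $Y_\C$. Hence $Y_\C$ contains a nonzero trigonometric polynomial. Choose one whose Fourier support has the smallest possible cardinality.

For $r\ne0$, the operator $\mathsf V^{(0)}\mathsf H^{(r)}$ annihilates the modes with $k_1=0$. It translates all other modes by $(0,r)$, with nonzero weights. For $s\neq0$, the operator $\mathsf V^{(s)}\mathsf H^{(0)}$ annihilates the modes with $k_2=0$ and translates all others by $(s,0)$, again with nonzero weights. Call these operators \emph{moves}. By minimality, a move annihilates either all of the support or none of it. In the second case the image is again minimal.

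It follows that if one point of a minimal support lies on a coordinate axis, then the whole support lies on that axis. Now any point of $\Z^2\setminus\{0\}$ can be carried to any other by moves. Fix $k$ in the support. Carrying it to $(1,0)$ shows that all points of the support have the same second coordinate. Carrying it to $(0,1)$ shows that they have the same first coordinate. So the support is $\{k\}$, and $e_k\in Y_\C$. Applying further moves gives $e_{k'}\in Y_\C$ for all $k'\ne0$.
\end{proof}

\subsection{Strange eigenmodes for the Pierrehumbert model}\label{sub:wrap}

\begin{proof}[Proof of Theorem \ref{thm:pierre}]
The flow \eqref{eq:pierre} is stationary with $T=2\tau$. Take $\mu=1$, so that $n=4$. For $v=(\sin(x_2-\beta),0)$, only $\sqrt2\cos x_1$ and $\sqrt2\sin x_1$ contribute to \eqref{eq:q}. For each of them, $v\cdot\nabla\varphi$ has squared norm $1/2$ and lies in the eigenspace of $-\Delta$ with eigenvalue $2$. Hence $q(v)=1$, and the same holds for the vertical shear. Since $|\lambda_1|\le\frac14\sum_{j\le4}|\lambda_j|$, Theorem \ref{thm:stat} gives \eqref{eq:quarter}.

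The set $\mathcal N=\mathcal Z\cup\{\lambda=-\infty\}$ is polar by Theorem \ref{thm:stat}. Fix $\kappa\notin\mathcal N$. Let $H=E(\uo)\oplus F(\uo)$ be the splitting of Theorem \ref{thm:MET} for $\mathcal L_\uo=L_{\omega_1}$. By its description there, $F(\uo)$ depends only on $\omega_1,\omega_2,\dots$, and
\[
\rho_0\in F(\uo)\iff L_{\omega_N}\cdots L_{\omega_1}\rho_0\in F(\theta^N\uo).
\]
We claim that the event $\mathcal G=\{\rho_0\in F(\uo)\}$ has probability zero for each $\rho_0\ne0$.

Let $Y_N$ be the span of the vectors $L_{\omega_N}\cdots L_{\omega_1}\rho_0$ over all choices of the phases, with $Y_0=\R\rho_0$. Condition on $\omega_{N+1},\omega_{N+2},\dots$. The component of $L_{\omega_N}\cdots L_{\omega_1}\rho_0$ orthogonal to $F(\theta^N\uo)$ is then a real-analytic function on the connected manifold $\T^{2N}$. It vanishes either identically or only on a null set. Up to a null event, therefore,
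\[
\mathcal G=\{Y_N\subset F(\theta^N\uo)\}.
\]
Thus $\mathcal G$ is independent of $\omega_1,\dots,\omega_N$ for every $N$. Since it is determined by $(\omega_N)_{N\ge1}$, its probability is $0$ or $1$.

Suppose it were $1$. By stationarity, almost surely $Y_N\subset F(\uo)$ for all $N\ge0$. The closed span of the $Y_N$ would then be a nonzero proper subspace invariant under every $L_\omega$. This contradicts Proposition \ref{prop:irred}, and the claim follows.

Almost surely, then, $\rho_0=e+f$ with $0\ne e\in E(\uo)$ and $f\in F(\uo)$. The vector $\mathcal L^N_\uo e$ lies in $E(\theta^N\uo)$ and has exponent $2\tau\lambda(\kappa)$ per period. The exponent of $\mathcal L^N_\uo f$ is strictly smaller. This proves both limits along the times $2N\tau$. The first extends to all times because $\|\rho^\kappa(t)\|$ is nonincreasing.
\end{proof}

\appendix

\section{The sine shear at small P\'eclet number}\label{app:shear}

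For real $\zeta$, let $T_\zeta=\partial_y^2-i\zeta\sin y$ act on $L^2(\T)$, with normalized measure.

\begin{lem}\label{lem:shear}
For small $|\zeta|$, the operator $T_\zeta$ has a simple eigenvalue $\gamma(\zeta)=-\zeta^2/2+O(\zeta^3)$. It has an eigenfunction $\phi_\zeta=1+O(\zeta)$ such that, for each $j\in\Z$,
\[
\widehat\phi_\zeta(j)=c_j\zeta^{|j|}+O(\zeta^{|j|+1}),\qquad c_j\ne0 .
\]
Moreover, uniformly in $s\ge0$ and small $\zeta$,
\[
\Big\|\ee^{sT_\zeta}g-\ee^{s\gamma(\zeta)}\,\frac{\int g\phi_\zeta}{\int\phi_\zeta^2}\,\phi_\zeta\Big\|\le C\ee^{-s/2}\|g\| .
\]
\end{lem}

\begin{proof}
The operator $T_0$ is self-adjoint, $0$ is a simple eigenvalue, and the rest of its spectrum lies in $(-\infty,-1]$. The perturbation has norm $|\zeta|$. Analytic perturbation theory \cite{Kato} gives $\gamma$ and $\phi_\zeta$, analytic in $\zeta$, with $\gamma(0)=0$, $\phi_0=1$ and $\widehat\phi_\zeta(0)=1$. The contour integral formula for the semigroup gives the remainder bound. The spectral projection has the stated form because $T_\zeta$ is symmetric for the bilinear form $\int fg$.

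In Fourier variables the eigenvalue equation reads
\[
(j^2+\gamma)\,\widehat\phi_\zeta(j)=-\frac\zeta2\big(\widehat\phi_\zeta(j-1)-\widehat\phi_\zeta(j+1)\big).
\]
By induction on $l$, we get $\widehat\phi_\zeta(j)=O(\zeta^l)$ whenever $|j|\ge l$. Comparing leading terms gives $c_0=1$ and $c_{\pm j}=\mp c_{\pm(j-1)}/(2j^2)$ for $j\ge1$. The equation at $j=0$ then gives the expansion of $\gamma$.
\end{proof}

\begin{prop}\label{prop:taylor}
Let $\mu=1$ and $t,\eps>0$. For integers $K\ge2$, let $u_K=(\sqrt2K\sin(Kx_2),0,\dots,0)$. The right side of \eqref{eq:sharp} equals $2t$, and the left side tends to $2t$ as $K\to\infty$.
\end{prop}

\begin{proof}
Only $\sqrt2\cos x_1$ and $\sqrt2\sin x_1$ contribute to \eqref{eq:q}. For each of them, $\|u_K\cdot\nabla\varphi\|^2=K^2$ and $\mu_l-\mu_j=K^2$. So $q(u_K)=2$.

The flow does not act on the modes $\ee^{\pm ix_j}$ with $j\ge2$. The solution with datum $\ee^{ix_1}$ is $\ee^{-\kappa t}\ee^{ix_1}g(Kx_2)$, where
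\[
g=\exp(\kappa K^2t\,T_\zeta)1,\qquad\zeta=\frac{\sqrt2}{\kappa K}.
\]
By Lemma \ref{lem:shear}, $\widehat g(0)\to\ee^{-t/\kappa}$ as $K\to\infty$, for each $\kappa>0$. The mode $\ee^{-ix_1}$ gives the complex conjugate. The integrand in \eqref{eq:sharp} is therefore $-2\kappa\log|\widehat g(0)|$, and it tends to $2t$. Fatou's lemma and \eqref{eq:sharp} complete the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Avellaneda and A. J. Majda, \emph{An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows}, Comm. Math. Phys. \textbf{138} (1991), 339--391.

\bibitem{Bat} G. K. Batchelor, \emph{Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1}, J. Fluid Mech. \textbf{5} (1959), 113--133.

\bibitem{BBPS} J. Bedrossian, A. Blumenthal, and S. Punshon-Smith, \emph{Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes}, Probab. Theory Related Fields \textbf{179} (2021), 777--834.

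\bibitem{BC} A. Blumenthal and W. Cooperman, \emph{Sparse power spectrum for passive scalars under Pierrehumbert flow}, arXiv:2610.31241.

\bibitem{BCG} A. Blumenthal, M. Coti Zelati, and R. S. Gvalani, \emph{Exponential mixing for random dynamical systems and an example of Pierrehumbert}, Ann. Probab. \textbf{51} (2023), 1559--1601.

\bibitem{CC} R. Chemnitz and D. Chemnitz, \emph{Mixing at the Batchelor scale for white-in-time flows}, preprint (2025).

\bibitem{CIS} W. Cooperman, G. Iyer, and S. Son, \emph{A Harris theorem for enhanced dissipation, and an example of Pierrehumbert}, Nonlinearity \textbf{38} (2025).

\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. \textbf{203} (1999), 341--347.

\bibitem{Den} S. A. Denisov, \emph{The generic behavior of solutions to some evolution equations: asymptotics and Sobolev norms}, Discrete Contin. Dyn. Syst. \textbf{30} (2011), 77--113.

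\bibitem{Garnett} J. B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{GTQ} C. Gonz\'alez-Tokman and A. Quas, \emph{A semi-invertible operator Oseledets theorem}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 1230--1272.

\bibitem{HPRY} M. Hairer, S. Punshon-Smith, T. Rosati, and J. Yoo, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, preprint (2024).

\bibitem{Herman} M. R. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

\bibitem{HX} Y. Huang and X. Xu, \emph{Exponential lower bounds for the advection-diffusion equation with shear flows}, preprint (2025).

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, second ed., Springer, 1976.

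\bibitem{LH} W. Liu and G. Haller, \emph{Strange eigenmodes and decay of variance in the mixing of diffusive tracers}, Phys. D \textbf{188} (2004), 1--39.

\bibitem{MD} C. J. Miles and C. R. Doering, \emph{Diffusion-limited mixing by incompressible flows}, Nonlinearity \textbf{31} (2018), 2346--2359.

\bibitem{Pie} R. T. Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals \textbf{4} (1994), 1091--1110.

\bibitem{Poon} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations \textbf{21} (1996), 521--539.

\bibitem{Ransford} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem{Rowan} K. Rowan, \emph{Superexponential dissipation enhancement on $\T^d$}, preprint (2025).

\bibitem{Ruelle} D. Ruelle, \emph{Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. (2) \textbf{115} (1982), 243--290.

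\bibitem{Stacy} D. Stacy, \emph{Lyapunov exponents for passive scalars in white-in-time flows}, arXiv:2609.26588.

\bibitem{Taylor} G. I. Taylor, \emph{Dispersion of soluble matter in solvent flowing slowly through a tube}, Proc. Roy. Soc. London Ser. A \textbf{219} (1953), 186--203.

\end{thebibliography}

\end{document}
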